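\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}{\normalfont\itshape}}
\makeatother

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The law of the maximum and complete persistence expansions]
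{The law of the maximum of fractional Brownian motion and complete
persistence expansions for Gaussian processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(M\) be the maximum on \([0,1]\) of a fractional Brownian motion with
Hurst index \(H\). For \(H<1/2\) we show that the distribution function of
\(M\) is a generalised power series,
\[
  \PP(M\leq x)=\sum_{n\geq1}c_n\,x^{\theta_n/H},
\]
which converges absolutely for every \(x>0\). The exponents \(\theta_n\) are
the eigenvalues of a self-adjoint operator. They are determined by a trace
formula and include \(1-H,2-H,\ldots\). For every \(H\in(0,1)\) we expand the
persistence probability to all orders; only the leading term was known. We
then prove that such expansions are a general phenomenon. If the covariance of
a stationary Gaussian process is H\"older continuous and can be expanded to all
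orders in decaying exponentials, then the probability of staying in a given
interval or half-line up to time \(t\) has such an expansion too. The same
holds, in logarithmic time, for the persistence probabilities of the associated
self-similar processes. No Markov property, positivity of correlations or
exact solvability is required.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\paragraph{The maximum of fractional Brownian motion.}
Let \(B\) be a fractional Brownian motion with Hurst index \(H\in(0,1)\), so
that \(B_0=0\) and \(\EE(B_t-B_s)^2=|t-s|^{2H}\). Put
\[
  M:=\max_{0\leq t\leq1}B_t,\qquad
  p_H(T):=\PP(B_t\leq1\text{ for }0\leq t\leq T)=\PP(M\leq T^{-H}).
\]
For \(H=1/2\) the law of \(M\) follows from the reflection principle:
\begin{equation}\label{eq:brownian}
  \PP(M\leq x)=\sqrt{\frac2\pi}\,\sum_{n\geq0}
  \frac{(-1)^n\,x^{2n+1}}{2^n\,n!\,(2n+1)} .
\end{equation}
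For other values of \(H\), the problem of describing this law goes back to
Sinai \cite{Sinai}. Lanjri Za\"idi and Nualart \cite{LN} showed that \(M\) has
a smooth density, and Delorme and Wiese \cite{DW} computed the density formally
to first order in \(H-1/2\). Much of the rigorous work concerns the lower
tail. Molchan \cite{Molchan} proved that \(p_H(T)=T^{-(1-H)+o(1)}\), and the
error was reduced to logarithmic factors in \cite{Aurzada,AGP}. M\"onch
\cite{Moench} analysed the path near its maximum and obtained
\(p_H(T)\sim\mathsf C_HT^{-(1-H)}\) for \(H<1/2\). The strongest result so far
is due to Hashorva and Novikov \cite{HN}: for every \(H\in(0,1)\),
\begin{equation}\label{eq:HN}
  p_H(T)=\mathsf C_H\,T^{-(1-H)}\bigl(1+O(T^{-\min(H,1-H)})\bigr).
\end{equation}

These persistence results concern the counterpart of the first term of
\eqref{eq:brownian}. We obtain the counterpart of the whole series. For
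\(H<1/2\) it converges for all \(x>0\), and so represents the law of \(M\)
exactly. For \(H>1/2\) we obtain it as an asymptotic expansion to all orders.

\paragraph{Persistence of stationary Gaussian processes.}
In logarithmic time the question is an instance of the problem of Rice
\cite{Rice} and Slepian \cite{Slepian}: for a stationary Gaussian process
\(X\), determine the behaviour of \(\PP(X_s\geq0\text{ for }0\leq s\leq t)\)
for large \(t\). See \cite{BMS} for a survey. The general theory mostly
addresses the exponential rate, whose existence was established under mild
spectral conditions by Feldheim, Feldheim and Mukherjee \cite{FFM}. Exact
formulas are available for a few covariances, among them those of Wong
\cite{Wong} and Shepp \cite{Shepp} and the covariance \(1/\cosh(t/2)\)
\cite{PS,FTZ,DC}.

Our second theorem says that an expansion in exponentials to all orders passes
from the covariance to the persistence probability. It covers the covariance
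\(e^{-t^2}\), all rational spectral densities, and the heat equation with
white-noise initial data in every dimension. It also covers integrated
fractional Brownian motion and the Riemann--Liouville processes.

\paragraph{Methods and related work.}
We write the Lamperti transform of \(B\) as a linear functional of an
infinite-dimensional Ornstein--Uhlenbeck process. Markovian representations of
\(B\) go back to Carmona and Coutin \cite{CC}. In logarithmic time the
relaxation rates form the discrete sequence \(H,1-H,2-H,\ldots\), and this makes
the killed semigroup compact. The constant barrier decays at exactly the rate
\(H\), so it can be absorbed into the initial condition. For \(H<1/2\) the
Markov process is reversible, which is a form of the reflection positivity
studied by Jorgensen, Neeb and \'Olafsson \cite{JNO}. Persistence exponents of
Markov chains were identified with eigenvalues in \cite{AMZ,AK}. The
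exponential series for the Lamperti covariance is also used in \cite{HN}. The
proof there is by coupling; the authors mention having explored an operator
approach, which they do not present. To locate eigenvalues we use the growth
of the expected maximum, an idea from \cite{Molchan,AGP}.

This method cannot work in general. If \(X\) has analytic paths, its past
determines its future, and no Markovian representation has compact transition
operators. For the general theorem we instead separate finitely many slow
modes from a remainder with very short memory, and treat the remainder by a
cluster expansion. The resulting renewal equation is of the kind used in
Ornstein--Zernike theory \cite{CIV} and in dynamics \cite{Sarig}. The exponents
play the role of Ruelle's resonances \cite{Ruelle}.

\paragraph{Organisation of the paper.}
The two theorems are stated in Section~\ref{sec:main}.
Section~\ref{sec:fbm} treats fractional Brownian motion, and
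Section~\ref{sec:general} treats general Gaussian processes. The two proofs
are independent of each other and of \cite{Moench,HN}.

\section{Main results}\label{sec:main}

An \emph{exponential polynomial} is a finite sum
\(\pi(t)=\sum_ja_jt^{m_j}e^{-\vartheta_jt}\) with
\(a_j,\vartheta_j\in\mathbb C\) and integers \(m_j\geq0\). We call the
\(\vartheta_j\) its exponents.

\begin{definition}
A function \(\varphi\) on \([0,\infty)\) has a \emph{complete expansion} if for
every \(A>0\) there is an exponential polynomial \(\pi\) such that
\(\varphi(t)=\pi(t)+O(e^{-At})\) as \(t\to\infty\).
\end{definition}

An exponential polynomial that is \(o(e^{-At})\) has only exponents with real
part greater than \(A\). The terms of a complete expansion are therefore unique.

\subsection{The law of the maximum}

The Lamperti transform \(e^{-Ht}B_{e^t}\) is stationary with covariance
\begin{equation}\label{eq:rH}
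  r_H(t)=\tfrac12\bigl(e^{-H|t|}+e^{H|t|}-e^{H|t|}(1-e^{-|t|})^{2H}\bigr).
\end{equation}
Put \(\lambda_0:=H\) and \(\lambda_k:=k-H\) for \(k\geq1\). For \(\beta>0\),
let \(X^{(\beta)}\) be the continuous \(\beta\)-periodic centred Gaussian
process with covariance \(\sum_{n\in\mathbb Z}r_H(t+n\beta)\).

\begin{maintheorem}\label{thm:A}
The following assertions hold.
\begin{enumerate}[label=\textup{(A.\arabic*)},leftmargin=*]
\item\label{A1}\emph{Exact series.}
Let \(H<1/2\). There are real numbers
\(1-H=\theta_1\leq\theta_2\leq\cdots\) tending to infinity and functions
\(\phi_n\in L^1(0,\infty)\) such that, for every \(x>0\),
\begin{equation}\label{eq:killed}
  \PP(M\leq x,\ x-B_1\in\dd y)=\sum_{n\geq1}x^{\theta_n/H}\phi_n(y)\,\dd y,
\end{equation}
with absolute convergence in \(L^1\). With \(c_n:=\int\phi_n\),
\begin{equation}\label{eq:series}
  \PP(M\leq x)=\sum_{n\geq1}c_nx^{\theta_n/H},\qquad
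  \sum_{n\geq1}|c_n|\,x^{\theta_n/H}\leq e^{x^2},\qquad x>0.
\end{equation}
Moreover, there are \(\alpha_n\geq0\) such that
\begin{equation}\label{eq:arcsine}
  \PP(B_t\geq0\text{ for }u\leq t\leq1)=\sum_{n\geq1}\alpha_nu^{\theta_n},
  \qquad0<u\leq1.
\end{equation}

\item\label{A2}\emph{The exponents.}
Let \(H<1/2\). The sequence \((\theta_n)\) can be taken to be the one
determined by
\begin{equation}\label{eq:trace}
  \sum_{n\geq1}e^{-\beta\theta_n}
  =\PP\bigl(X^{(\beta)}_t\geq0\text{ for all }t\bigr)
   \prod_{k\geq0}\frac1{1-e^{-\beta\lambda_k}},\qquad\beta>0.
\end{equation}
It contains \(k-H\) for every integer \(k\geq1\), and
\(\log\#\{n:\theta_n\leq E\}\sim\pi\sqrt{2E/3}\) as \(E\to\infty\).

\item\label{A3}\emph{Every Hurst index.}
Let \(H\in(0,1)\). There is \(\mathsf C_H\in(0,\infty)\) such that, for every
\(A>0\),
\begin{equation}\label{eq:allH}
  p_H(T)=\mathsf C_HT^{-(1-H)}+\sum_ja_jT^{-\vartheta_j}(\log T)^{m_j}
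  +O(T^{-A}),\qquad T\to\infty,
\end{equation}
where the sum is finite and \(\Re\vartheta_j>1-H\).
\end{enumerate}
\end{maintheorem}

\begin{remark}
By \eqref{eq:series}, for \(H<1/2\) the map
\(\zeta\mapsto\PP(M\leq e^\zeta)\) extends to an entire function. In
particular, the density of \(M\) is real-analytic on \((0,\infty)\), and the
first passage time at level one has density
\(\sum_nc_n\theta_nT^{-1-\theta_n}\) for all \(T>0\). Formula
\eqref{eq:killed} takes the place of the method of images, and
\eqref{eq:arcsine} that of the arcsine law for the last zero.
\end{remark}

\begin{remark}
We have no closed form for the coefficients, or for the exponents other than
\(k-H\), and we do not claim that every \(c_n\) is nonzero. For \(H>1/2\) we do
not know whether the exponents are real or whether the expansion converges.
The first term of \eqref{eq:allH} is the one found in \cite{Moench,HN}, and
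\eqref{eq:HN} shows that the other terms have
\(\Re\vartheta_j\geq\min(1,2-2H)\).
\end{remark}

\subsection{Complete expansions for Gaussian processes}

\begin{definition}
A real stationary covariance \(r\) with \(r(0)>0\) is \emph{admissible} if it
is H\"older continuous at zero, tends to zero at infinity, and has a complete
expansion.
\end{definition}

\begin{maintheorem}\label{thm:B}
Let \(X\) be a continuous centred stationary Gaussian process with admissible
covariance.
\begin{enumerate}[label=\textup{(B.\arabic*)},leftmargin=*]
\item\label{B1}\emph{Stationary processes.}
For every closed interval \(J\subset\R\), bounded or not, the function
\[
  t\longmapsto\PP(X_s\in J\text{ for }0\leq s\leq t)
\]
has a complete expansion.
\item\label{B2}\emph{Self-similar processes.}
Let \(H>0\), and let \(Z_u:=u^HX_{\log u}\) be the associated \(H\)-self-similar
process. Then
\[
  t\longmapsto\PP(Z_u\leq1\text{ for }0<u\leq e^t)
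\]
has a complete expansion.
\end{enumerate}
In particular, the Laplace transforms of both functions are meromorphic on
\(\mathbb C\).
\end{maintheorem}

\begin{remark}[Examples]
Admissible covariances include \(e^{-t^2}\), \(\cosh(t/2)^{-d/2}\) for \(d>0\),
those with rational spectral density, and H\"older covariances of compact
support. Part~\ref{B2} applies to fractional, integrated fractional,
sub-fractional and bifractional Brownian motion and to the Riemann--Liouville
processes. In each case the binomial series expands \(\EE[Z_uZ_1]\) in powers
of \(u\) as \(u\downarrow0\). The expansion in Theorem~\ref{thm:B} is zero
exactly when the probability decays faster than every exponential. If
\(r\geq0\), Slepian's inequality excludes this in \ref{B2}, and in \ref{B1} for
half-lines.
\end{remark}

\begin{remark}[Rice's problem]
Suppose also that \(X\) has \(C^1\) paths. Let \(\iota\) be the intensity of
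upcrossings of a level \(b\), and let \(\overline F(t)\) be the Palm probability
that an excursion above \(b\) lasts longer than \(t\). If \(q\) is the function
in \ref{B1} for \(J=[b,\infty)\), then
\(q(t)-q(t')=\iota\int_t^{t'}\overline F\). Since \(\overline F\) is monotone,
\(\iota\overline F(t)\) lies between the left and right difference quotients of
\(-q\) with step \(e^{-At/2}\). Hence \(q=\pi+O(e^{-At})\) implies
\(\iota\overline F=-\pi'+O(e^{-At/2})\). Thus the tail of the level-crossing
intervals has a complete expansion as well.
\end{remark}

\section{The law of the maximum: proof of Theorem~\ref{thm:A}}\label{sec:fbm}

We first construct a Markovian representation and its killed semigroup. We then
locate the top of the spectrum, which proves \ref{A3}. Parts \ref{A1} and
\ref{A2} follow from reversibility. By symmetry we may work with lower
barriers throughout.

\subsection{The Markovian representation}

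Let \(\mu\) be the standard Gaussian product measure on \(\R^{\mathbb N_0}\),
and let \(e_0:=(1,0,0,\ldots)\).

\begin{lemma}\label{lem:lift}
For every \(H\in(0,1)\) there are a stationary Gaussian Markov process
\(\xi(t)=(\xi_k(t))_{k\geq0}\) with marginal law \(\mu\) and a unit vector
\(\gamma\in\ell^2\) with \(\gamma_0>0\) such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With \(\ell(z):=\sum_k\gamma_kz_k\), the process \(X_t:=\ell(\xi(t))\)
has covariance \(r_H\).
\item For every \(c\in\R\), the process \(\xi(t)+ce^{-Ht}e_0\) is Markov with
the same transition operators \(P_t\) as \(\xi\).
\item The operator \(P_t\) is Hilbert--Schmidt on \(L^2(\mu)\) for all large
\(t\).
\end{enumerate}
If \(H\leq1/2\), then \(\xi\) is reversible, \(\gamma_0^2=1/2\), and
\textup{(iii)} holds for every \(t>0\).
\end{lemma}

\begin{proof}
Let \(O_k\), \(k\geq0\), be independent stationary Ornstein--Uhlenbeck processes
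with covariances \(e^{-\lambda_k|t|}\). We use the following consequence of
Mehler's formula. If the matrix \(C_t:=(\EE[\xi_j(0)\xi_k(t)])_{j,k}\) is
Hilbert--Schmidt with singular values \(s_i<1\), then
\begin{equation}\label{eq:mehler}
  \|P_t\|_{\mathrm{HS}}^2=\prod_i(1-s_i^2)^{-1}<\infty.
\end{equation}

Suppose that \(H\leq1/2\). The binomial series turns \eqref{eq:rH} into
\[
  r_H(t)=\sum_{k\geq0}b_ke^{-\lambda_k|t|},\qquad
  b_0=\frac12,\qquad
  b_k=\frac{(-1)^{k+1}}2\binom{2H}k\geq0\quad(k\geq1),
\]
and \(\sum_kb_k=1\). Take \(\xi_k:=O_k\) and \(\gamma_k:=\sqrt{b_k}\). This
process is reversible and satisfies (i). Property (ii) holds because
\(e^{-Ht}\) solves the homogeneous Langevin equation of \(O_0\). Property (iii)
is \eqref{eq:mehler} with \(s_k=e^{-\lambda_kt}\).

Suppose that \(H>1/2\). Then
\(H(2H-1)(2\sinh(|t|/2))^{2H-2}=\sum_{k\geq1}d_ke^{-\lambda_k|t|}\) for
\(t\neq0\), with all \(d_k>0\). Put
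\[
  X_t:=\sum_{k\geq1}\sqrt{d_k}\int_{-\infty}^te^{-H(t-s)}O_k(s)\,\dd s.
\]
Substitute \(u=e^s\) and \(u'=e^{s'}\) in
\(\EE[B_aB_b]=H(2H-1)\int_0^a\int_0^b|u-u'|^{2H-2}\,\dd u'\,\dd u\). By
Tonelli's theorem, the series for \(X_t\) converges in \(L^2\) and has
covariance \(r_H\). For \(k\geq1\) set \(\xi_k:=O_k\) and
\(\gamma_k:=\EE[X_0O_k(0)]\). Define \(\gamma_0>0\) and a unit-variance process
\(\xi_0\) by
\[
  \gamma_0\xi_0(t)=X_t-\sum_{k\geq1}\gamma_kO_k(t).
\]
The right side is nonzero, since the \(O_k\) are independent and the first
summand of \(X_t\) is not a multiple of \(O_1(t)\). Thus \(\xi(t)\) has law
\(\mu\) and (i) holds.

For \(u>0\), the difference \(X_{t+u}-e^{-Hu}X_t\) is a functional of
\((O_k)_{k\geq1}\) on \([t,t+u]\). This gives the Markov property. It also
gives (ii), because the difference is unchanged when a multiple of \(e^{-Ht}\)
is added to \(X_t\). Finally,
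\[
  \|C_t\|_{\mathrm{HS}}^2=\sum_{k\geq1}e^{-2\lambda_kt}
  +\bigl\|\EE[\xi_0(t)\mid\xi(0)]\bigr\|_2^2 .
\]
The last term tends to zero, since \(\xi\) is a causal moving average of the
Brownian motions driving the \(O_k\). So \eqref{eq:mehler} applies for large
\(t\).
\end{proof}

We take the continuous version of \(X\) and realise \(B\) as
\(B_{e^t}=e^{Ht}X_t\). Let \(\mathcal H\) be the \(L^2\)-space of \(\mu\)
restricted to \(\{\ell>0\}\), and let \(\one\in\mathcal H\) be the constant
function. Define
\[
  K_tF(\xi(0)):=\EE\bigl[F(\xi(t));\ X_s\geq0\text{ for }0\leq s\leq t
  \bigm|\xi(0)\bigr].
\]
By the Markov property, \((K_t)\) is a semigroup of positive contractions on
\(\mathcal H\). It is strongly continuous, because \((P_t)\) is and
\(\PP(X_0>0,\min_{[0,t]}X<0)\to0\) as \(t\downarrow0\). Since
\(0\leq K_t\leq P_t\), the operator \(K_t\) is Hilbert--Schmidt whenever
\(P_t\) is.

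The semigroup is therefore eventually compact. Write \(-\mathcal L\) for its
generator. By \cite[Corollary~V.3.2]{EN}, the spectrum of \(\mathcal L\)
consists of eigenvalues of finite algebraic multiplicity, with finitely many in
each half-plane \(\{\Re\vartheta\leq A\}\). If \(\Pi_A\) is the corresponding
finite-rank spectral projection, then
\begin{equation}\label{eq:EN}
  \|K_t-\Pi_AK_t\|=O(e^{-At}).
\end{equation}
Hence every matrix element \(\langle w,K_tF\rangle\) has a complete expansion
whose exponents are eigenvalues of \(\mathcal L\).

\paragraph{Entrance laws.}
For \(y\in\R\), put \(\xi^y(t):=\xi(t)+y\gamma_0^{-1}e^{-Ht}e_0\). Then
\(\ell(\xi^y(t))=e^{-Ht}(y+B_{e^t})\). The law of \(\xi^y(t)\) has a strictly
positive density \(\varrho_{y,t}\) with respect to \(\mu\), and
\begin{equation}\label{eq:shift}
  \|\varrho_{y,t}\|_p
  =\exp\Bigl(\frac{(p-1)\,y^2e^{-2Ht}}{2\gamma_0^2}\Bigr),\qquad1\leq p<\infty.
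\end{equation}
Let \(E\) be an event determined by \(B\) on \([0,e^s]\), and let \(w\) be the
density of \(\PP(E,\ \xi^y(s)\in\cdot\,)\) on \(\{\ell>0\}\). Then
\(0\leq w\leq\varrho_{y,s}\), and Lemma~\ref{lem:lift}(ii) gives
\begin{equation}\label{eq:markov}
  \EE\bigl[F(\xi^y(s+t));\ E,\ y+B\geq0\text{ on }[e^s,e^{s+t}]\bigr]
  =\langle w,K_tF\rangle,\qquad F\in\mathcal H.
\end{equation}
Let \(v_s\), \(s\in\R\), be this density for \(y=1\) and
\(E=\{1+B\geq0\text{ on }[0,e^s]\}\). Then
\begin{equation}\label{eq:entrance}
  v_{s+t}=K_t^*v_s,\qquad\|v_s\|_2\leq\|\varrho_{1,s}\|_2,\qquad
  p_H(e^t)=\langle v_0,K_t\one\rangle\quad(t\geq0).
\end{equation}

\subsection{The top of the spectrum}

\begin{proposition}\label{prop:top}
Each number \(k-H\), \(k\geq1\), is an eigenvalue of \(\mathcal L\). Every
eigenvalue other than \(1-H\) has real part greater than \(1-H\). Moreover,
\(e^{(1-H)t}K_t\one\) converges in \(\mathcal H\) to a nonzero function
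\(\psi\geq0\).
\end{proposition}

\begin{proof}
Stationarity of the increments and self-similarity give, for \(T>1\),
\begin{equation}\label{eq:identity}
\begin{split}
  \int_\R\PP\Bigl(\min_{[0,1]}(y+B)<0\leq\min_{[1,T]}(y+B)\Bigr)\dd y
  &=\EE\Bigl[\min_{[1,T]}B-\min_{[0,T]}B\Bigr]\\
  &=\bigl(T^H-(T-1)^H\bigr)\EE[M].
\end{split}
\end{equation}
Fix \(s>0\). Let \(E_y\) be the event on the left with \(T=e^s\), and let
\(w_y\) be the corresponding density in \eqref{eq:markov}. On \(E_y\) the path
\(y+B\) has a zero in \([0,1]\), so \(\|w_y\|_1\leq Ce^{-cy^2}\) with constants
independent of \(s\). By \eqref{eq:shift} and the inequality
\(\|w_y\|_2\leq\|w_y\|_1^{1/4}\|w_y\|_3^{3/4}\), we can choose \(s\) so large
that \(w:=\int w_y\,\dd y\) belongs to \(\mathcal H\). Then
\eqref{eq:markov} and \eqref{eq:identity} give
\begin{equation}\label{eq:binomial}
  \langle w,K_t\one\rangle
  =\EE[M]\sum_{k\geq1}(-1)^{k+1}\binom Hke^{-(k-H)(s+t)}.
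\end{equation}
No coefficient vanishes, so every \(k-H\) is an eigenvalue.

Next restrict the integral in \eqref{eq:identity} to \(y\in[-1,0)\), where the
first inequality in the event is automatic. This shows that
\[
  \langle\varrho_{-1,0},K_t\one\rangle
  =\PP(B\geq1\text{ on }[1,e^t])\leq Ce^{-(1-H)t}.
\]
As \(\varrho_{-1,0}>0\), the map \(F\mapsto\langle\varrho_{-1,0},|F|\rangle\)
is a norm. On the finite-dimensional range of \(\Pi_1\) it is equivalent to
\(\|\cdot\|_2\). Together with \eqref{eq:EN}, this yields
\begin{equation}\label{eq:upper}
  \|K_t\one\|_2\leq Ce^{-(1-H)t}.
\end{equation}

Let \(\theta\leq1-H\) be the smallest real part of an eigenvalue. For large
\(t\), the operator \(K_t\) is compact and positive with spectral radius
\(e^{-\theta t}\). We use two classical facts about such operators
\cite[Chapter~V]{Schaefer}. The first is the Krein--Rutman theorem:
\(K_t^*\psi^*=e^{-\theta t}\psi^*\) for some nonzero \(\psi^*\geq0\). Thus
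\(\langle\psi^*,K_{nt}\one\rangle=e^{-n\theta t}\langle\psi^*,\one\rangle\),
and \eqref{eq:upper} forces \(\theta=1-H\). The second is that the peripheral
spectrum is cyclic: if \(e^{-\theta t}\zeta\) is in the spectrum and
\(|\zeta|=1\), then so is \(e^{-\theta t}\zeta^n\) for every \(n\). By
compactness, \(\zeta\) is then a root of unity. If \(\theta+i\omega\) is an
eigenvalue of \(\mathcal L\), it follows that \(e^{-i\omega t}\) is a root of
unity for all large real \(t\). Hence \(\omega=0\).

By \eqref{eq:EN}, the function \(e^{(1-H)t}K_t\one\) is therefore an
\(\mathcal H\)-valued polynomial in \(t\) up to an error tending to zero. By
\eqref{eq:upper} the polynomial is a constant \(\psi\), which is nonnegative.
By \eqref{eq:binomial}, \(\langle w,\psi\rangle>0\).
\end{proof}

\begin{proof}[Proof of \ref{A3}]
By \eqref{eq:EN} and \eqref{eq:entrance}, the function \(p_H(e^t)\) has a
complete expansion. By Proposition~\ref{prop:top}, it has the form
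\eqref{eq:allH} with \(\mathsf C_H=\langle v_0,\psi\rangle\). The covariance of
\(B\) is nonnegative on \([0,\infty)^2\), so Slepian's inequality gives
\[
  p_H(e^t)\geq p_H(1)\,\PP(B\geq0\text{ on }[1,e^t])
  =p_H(1)\langle\one,K_t\one\rangle.
\]
Hence \(\mathsf C_H\geq p_H(1)\langle\one,\psi\rangle>0\).
\end{proof}

\subsection{The rough case}

Let \(H<1/2\). By reversibility, \(K_t\) is self-adjoint, and it is
Hilbert--Schmidt for every \(t>0\). So there is a real orthonormal basis
\((\psi_n)\) of \(\mathcal H\) with \(K_t\psi_n=e^{-\theta_nt}\psi_n\), where
\(\theta_1\leq\theta_2\leq\cdots\) and \(\sum_ne^{-\theta_nt}<\infty\) for all
\(t>0\). By Proposition~\ref{prop:top}, \(\theta_1=1-H\) and every \(k-H\)
occurs in the sequence.

\begin{proof}[Proof of \ref{A1}]
By \eqref{eq:entrance}, the number
\(a_n:=e^{\theta_ns}\langle v_s,\psi_n\rangle\) does not depend on
\(s\in\R\). Given \(x>0\), choose \(s\) with \(x=e^{-Hs}\). Since
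\(\gamma_0^2=1/2\), equations \eqref{eq:shift} and \eqref{eq:entrance} give
\begin{equation}\label{eq:parseval}
  v_s=\sum_na_nx^{\theta_n/H}\psi_n,\qquad
  \sum_na_n^2x^{2\theta_n/H}\leq e^{2x^2}.
\end{equation}
The process \((e^{-Hs}(1+B_{e^su}))_{0\leq u\leq1}\) has the law of
\((x-B_u)_{0\leq u\leq1}\). The left side of \eqref{eq:killed} is therefore the
image of \(v_s\mu\) under \(\ell\). Let \(\phi_n\) be the density of the image
of \(a_n\psi_n\mu\). Applying \eqref{eq:parseval} at \(2x\), we get
\[
  x^{\theta_n/H}\|\phi_n\|_1\leq|a_n|\,x^{\theta_n/H}
  \leq e^{4x^2}2^{-\theta_n/H},
\]
which is summable. This proves \eqref{eq:killed}. Since
\(c_n=a_n\langle\psi_n,\one\rangle\), the bound in \eqref{eq:series} follows
from \eqref{eq:parseval} and the Cauchy--Schwarz inequality. Finally, the left
side of \eqref{eq:arcsine} equals \(\langle\one,K_t\one\rangle\) with
\(u=e^{-t}\). So \eqref{eq:arcsine} holds with
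\(\alpha_n=\langle\psi_n,\one\rangle^2\).
\end{proof}

\begin{proof}[Proof of \ref{A2}]
Put \(t=\beta/2\). Let \(\rho(z,z')\) be the kernel of \(P_t\) with respect to
\(\mu\). It is the \(L^2\)-convergent product of the Mehler kernels of the
coordinates. Let \(\sigma(z,z')\) be the probability that \(X\geq0\) on
\([0,t]\), given \(\xi(0)=z\) and \(\xi(t)=z'\). Both functions are symmetric,
and \(K_t\) has kernel \(\rho\sigma\). Hence
\[
  \sum_ne^{-\beta\theta_n}=\|K_t\|_{\mathrm{HS}}^2
  =\iint\sigma(z,z')\,\sigma(z',z)\,\rho(z,z')^2\,\mu(\dd z)\,\mu(\dd z').
\]
The measure \(\rho^2\,\mu\otimes\mu\) is a product over the coordinates, and by
\eqref{eq:mehler} its mass is \(\prod_k(1-e^{-\beta\lambda_k})^{-1}\). Sample
\((z,z')\) from its normalisation, and join \(z\) to \(z'\) and \(z'\) to \(z\)
by independent bridges of \(\xi\). The integral is the mass times the
probability that \(\ell\) is nonnegative along the resulting loop.

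The coordinates of the loop are independent. The finite-dimensional densities
of the \(k\)-th one are proportional to cyclic products of the transition
densities of \(O_k\). It is thus the periodic Ornstein--Uhlenbeck process, with
covariance
\[
  \Gamma_k(u)=\sum_{n\in\mathbb Z}e^{-\lambda_k|u+n\beta|}
  =\frac{e^{-\lambda_ku}+e^{-\lambda_k(\beta-u)}}{1-e^{-\lambda_k\beta}},
  \qquad0\leq u\leq\beta.
\]
Applying \(\ell\) to the loop gives \(X^{(\beta)}\), which proves
\eqref{eq:trace}.

For the counting function, note that \(\Gamma_k(0)\geq1\) and
\[
  \Gamma_k(0)-\Gamma_k(u)
  =\frac{(1-e^{-\lambda_ku})(1-e^{-\lambda_k(\beta-u)})}{1-e^{-\lambda_k\beta}}
  \leq1-e^{-\lambda_ku}.
\]
So the correlation function of \(X^{(\beta)}\) is at least \(r_H\) on
\([0,\beta]\). By Slepian's inequality, the probability in \eqref{eq:trace} is
at least \(\PP(X\geq0\text{ on }[0,\beta])\), which tends to \(1/2\) as
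\(\beta\downarrow0\). Comparison of the logarithm of the product with an
integral now gives
\[
  \log\sum_ne^{-\beta\theta_n}
  \sim-\frac1\beta\int_0^\infty\log(1-e^{-u})\,\dd u=\frac{\pi^2}{6\beta}.
\]
Kohlbecker's Tauberian theorem \cite[Theorem~4.12.1]{BGT} states that
\(\log\sum_ne^{-\beta\theta_n}\sim c/\beta\) is equivalent to
\(\log\#\{n:\theta_n\leq E\}\sim2\sqrt{cE}\). This completes the proof.
\end{proof}

\section{Complete expansions: proof of Theorem~\ref{thm:B}}\label{sec:general}

Fix the order \(A>0\) of the expansion. We first write \(X\) as a
finite-dimensional Markovian part plus a moving average whose kernel decays much
faster than \(e^{-A|t|}\). We then cut time into long blocks and expand the
dependence between distant blocks in clusters. The resulting renewal equation
gives an expansion with periodic coefficients. A comparison of two block
lengths removes the periodicity.

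Constants \(C\) may depend on \(r\), \(H\) and \(A\), but not on the block length
\(L\). In case \ref{B1} we put \(H=1\). We write
\(\widehat g(\omega)=\int g(t)e^{-i\omega t}\,\dd t\).

\subsection{Separation of the slow modes}

\begin{lemma}\label{lem:factor}
There is \(\alpha\in(0,1)\) with the following property. For every \(a>0\)
there are an exponential polynomial \(k\) and a function
\(h\in L^2(\R;\mathbb C)\) such that the exponents of \(k\) have positive real
parts and include \(H\), and such that \(g:=k\one_{(0,\infty)}+h\) satisfies
\begin{gather}
  r(t)=\int g(t+u)\overline{g(u)}\,\dd u,\label{eq:factor}\\
  \|g(\cdot+u)-g\|_2^2+\|h(\cdot+u)-h\|_2^2\leq C_a|u|^\alpha,
  \label{eq:modulus}\\
  \|h\one_{\{|t|\geq R\}}\|_2\leq C_ae^{-aR},\qquad R\geq0.\label{eq:decay}
\end{gather}
\end{lemma}

\begin{proof}
The covariance decays exponentially, so \(f:=\widehat r\) is nonnegative and
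integrable. Choose \(\alpha\in(0,1)\) below the H\"older exponent of \(r\).
Since \(|\omega|^\alpha\) is a multiple of
\(\int_0^\infty(1-\cos\omega t)t^{-1-\alpha}\,\dd t\), we have
\begin{equation}\label{eq:moment}
  \int(1+|\omega|)^\alpha f(\omega)\,\dd\omega<\infty.
\end{equation}

Fix \(b>\max(H,4a/\alpha)\), and let \(\Sigma:=\{|\Im\omega|<2b\}\). Write
\(r(t)=\pi(|t|)+O(e^{-3b|t|})\) with a real exponential polynomial \(\pi\)
tending to zero. Then \(f\) is the sum of a bounded holomorphic function on
\(\Sigma\) and a rational function. The latter vanishes at infinity, is real on
\(\R\), and has no real pole. Let \(p_1,\ldots,p_m\) be its poles in the upper
half-plane, with multiplicity, and put
\[
  Q(\omega):=\prod_{j=1}^m\frac{\omega-p_j}{\omega-3ib}.
\]
Write \(Q^*(\omega):=\overline{Q(\overline\omega)}\), and similarly for other
functions. The function \(F:=fQQ^*\) is bounded and holomorphic on \(\Sigma\),
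nonnegative on \(\R\), and not identically zero.

We factorise \(F\). The map \(\omega\mapsto\tanh(\pi\omega/(8b))\) identifies
\(\Sigma\) with the unit disc and commutes with conjugation. The zeros of \(F\)
satisfy the Blaschke condition and are symmetric under conjugation, and the real
ones have even order. Let \(\mathfrak b\) be the Blaschke product of the zeros
in the upper half of \(\Sigma\) and of the real zeros with half their orders.
Then \(F/(\mathfrak b\mathfrak b^*)\) is bounded, zero-free, and positive on
\(\R\). Hence \(G:=\mathfrak b\sqrt{F/(\mathfrak b\mathfrak b^*)}\) is bounded
and holomorphic on \(\Sigma\), and \(|G|^2=F\) on \(\R\). Define \(g\) by
\[
  \widehat g(\omega):=\frac{G(\omega)}{Q(\omega)}
  \Bigl(\frac{\omega+iH}{\omega-iH}\Bigr)^n,
\]
with \(n\) so large that \(iH\) is a pole. Then \(|\widehat g|^2=f\) on \(\R\),
which is \eqref{eq:factor}.

The function \(\widehat g\) has finitely many poles in \(\Sigma\), all in the
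upper half-plane. The sum of its principal parts is the Fourier transform of
\(k\one_{(0,\infty)}\) for an exponential polynomial \(k\) of the required kind.
Let \(\widehat h\) be the difference between \(\widehat g\) and this sum. It is
holomorphic on \(\Sigma\) and bounded on \(\{|\Im\omega|\leq b\}\). The
principal parts are \(O(1/|\omega|)\) and \(\alpha<1\), so \eqref{eq:moment}
also holds with \(|\widehat h|^2\) in place of \(f\). Plancherel's theorem gives
\eqref{eq:modulus}.

For \(N\geq1\), write \(h=h_1+h_2\) with
\(\widehat h_1(\omega)=\widehat h(\omega)e^{-\omega^2/N^2}\). Moving the contour
to \(\Im\omega=\pm b\) gives \(|h_1(t)|\leq C_aNe^{-b|t|}\), and the moment bound
gives \(\|h_2\|_2\leq C_aN^{-\alpha/2}\). The choice \(N=e^{bR/2}\) proves
\eqref{eq:decay}.
\end{proof}

We apply the lemma with \(a:=1000A\). Let \(W=W^1+iW^2\), where \(W^1,W^2\) are
independent two-sided Brownian motions. By \eqref{eq:factor} we may take
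\(X_t=\Re\int g(t-u)\,\dd W_u\).

Let \(V\) be the complex span of the translates of \(k\), regarded as functions
on \(\R\). This space is finite-dimensional and contains \(e^{-H\,\cdot}\). Put
\(\chi=0\) in case \ref{B1}. In case \ref{B2} put \(\chi=1\) and
\(J=(-\infty,0]\). Define the \(V\)-valued process
\[
  Y_t:=\int_{-\infty}^tk(t-u+\cdot\,)\,\dd W_u-\chi e^{-H(t+\cdot\,)}.
\]
For both values of \(\chi\), it satisfies the same recursion
\begin{equation}\label{eq:recursion}
  Y_{t'}=Y_t(t'-t+\cdot\,)+\int_t^{t'}k(t'-u+\cdot\,)\,\dd W_u,\qquad t<t'.
\end{equation}
By analyticity, the translates of \(k\) by the points of any open interval span
\(V\). The last integral is therefore a nondegenerate Gaussian vector in \(V\).
Finally,
\begin{equation}\label{eq:split}
  \widetilde X_t:=X_t-\chi e^{-Ht}
  =\Re\Bigl(Y_t(0)+\int_\R h(t-u)\,\dd W_u\Bigr).
\end{equation}
Let \(q(t)\) be the probability in Theorem~\ref{thm:B}. It is the probability
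that \(\widetilde X\in J\) on \([0,t]\) in case \ref{B1}, and on
\((-\infty,t]\) in case \ref{B2}.

\subsection{Local approximation of the constraint}

We use Nazarov's inequality \cite[Lemma~A.1]{CCK}. If
\(G_1,\ldots,G_p\) are centred and jointly Gaussian with variances at least
\(\sigma^2>0\), then, for all real \(m_1,\ldots,m_p,b\) and all \(\eta>0\),
\begin{equation}\label{eq:nazarov}
  \PP\bigl(b<\max_i(m_i+G_i)\leq b+\eta\bigr)
  \leq C_\sigma\,\eta\,\bigl(1+\sqrt{\log p}\bigr).
\end{equation}
From now on \(L\geq1\) is so large that \(\int_{-L}^L|g|^2\geq r(0)/2\).

\begin{lemma}\label{lem:stable}
Let \(\Delta\) be a compact interval of length at most \(L\), let \(E\) be an
interval containing the \(L\)-neighbourhood of \(\Delta\), and let \(E'\) be a
Borel set at distance at least \(R\) from \(\Delta\). Put
\[
  G_t:=\Re\int_Eg(t-u)\,\dd W_u,\qquad D_t:=\Re\int_{E'}h(t-u)\,\dd W_u.
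\]
For every deterministic \(m\in C(\Delta)\), the probability that exactly one of
the events \(\{m+G\in J\text{ on }\Delta\}\) and
\(\{m+G-D\in J\text{ on }\Delta\}\) occurs is at most \(CLe^{-aR/8}\). The
constant does not depend on \(m\).
\end{lemma}

\begin{proof}
Put \(\eta:=e^{-aR/4}\). By \eqref{eq:modulus}, the increments of \(G\) and
\(D\) have variance at most \(C|t-t'|^\alpha\). By \eqref{eq:decay},
\(\EE D_t^2\leq C\eta^8\) on \(\Delta\). Taking a geometric mean gives
\(\EE(D_t-D_{t'})^2\leq C\eta^4|t-t'|^{\alpha/2}\). Dudley's bound on unit
intervals now yields \(\EE\sup_\Delta|D|\leq CL\eta^2\).

Divide \(\Delta\) into \(p\leq2L/\rho\) closed cells of length at most
\(\rho:=\eta^{8/\alpha}\). By Dudley's bound again, the largest oscillation of
\(G\) on a cell has expectation at most \(CL\rho^{\alpha/4}=CL\eta^2\). So,
outside an event of probability \(CL\eta\), both this oscillation and
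\(\sup_\Delta|D|\) are at most \(\eta\).

If then exactly one of the two events occurs, the maximum or the minimum of
\(m+G\) on \(\Delta\) is within \(\eta\) of a finite endpoint \(b\) of \(J\).
Consider the maximum; the minimum is symmetric. Let \(t_i\) be a point of the
\(i\)-th cell, and let \(m_i\) be the maximum of \(m\) on that cell. Then
\(|\max_i(m_i+G_{t_i})-b|\leq2\eta\). Since \(\EE G_{t_i}^2\geq r(0)/2\),
inequality \eqref{eq:nazarov} bounds the probability of this by
\(C\eta(1+\sqrt{\log p})\leq CL\eta^{1/2}\).
\end{proof}

For \(j\in\mathbb Z\), let \(\omega_j:=(W_{jL+u}-W_{jL})_{0\leq u\leq L}\) be the
\(j\)-th block of noise, and put
\[
  S_j:=(Y_{(j-1)L},\omega_{j-1},\omega_j,\omega_{j+1}),\qquad
  \mathcal G_j:=\sigma(\omega_i:i\leq j+1).
\]
By \eqref{eq:recursion}, \((S_j)\) is a Markov chain for \((\mathcal G_j)\),
whose transition operator \(\mathsf P\) does not depend on \(\chi\). Let \(\nu\)
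be the law of \(S_0\) for \(\chi=0\); it is invariant. For \(\chi=1\) only the
first coordinate is shifted. So the laws of \(S_j\), \(j\geq0\), have densities
that are bounded in \(L^3(\nu)\).

The operator \(\mathsf P^4\) is Hilbert--Schmidt on \(L^2(\nu)\). Indeed,
\(S_0\) determines \(Y_{2L}\), and the noise blocks in \(S_4\) are independent
of \((S_0,Y_{3L})\). The kernel of \(\mathsf P^4\) is thus the density of the
nondegenerate Gaussian pair \((Y_{2L},Y_{3L})\) with respect to the product of
its marginals. This density is square integrable by Mehler's formula.

Fix \(N\geq1\) and \(s\in[0,L)\). Put \(\Delta_j:=[jL,(j+1)L]\) for
\(0\leq j<N\) and \(\Delta_N:=[NL,NL+s]\). For \(n\geq0\), put
\[
  \bar n:=\max(1,n-1),\qquad E_{j,n}:=[(j-\bar n)L,(j+\bar n+1)L].
\]
In case \ref{B2}, we extend \(\Delta_0\) and \(E_{0,n}\) to \(-\infty\). Let
\(w_j\) be the indicator that \(\widetilde X\in J\) on \(\Delta_j\), so that
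\[
  q(NL+s)=\EE\prod_{j=0}^Nw_j.
\]
Let \(w_j^n\) be the same indicator with the integral in \eqref{eq:split}
restricted to \(E_{j,n}\). Put \(d_j^0:=w_j^0\) and
\(d_j^n:=w_j^n-w_j^{n-1}\) for \(n\geq1\). Then \(d_j^n\) takes values in
\(\{-1,0,1\}\) and is \(\mathcal G_{j+n}\)-measurable. For \(j\geq1\) it is a
function of \(S_{j-n},\ldots,S_{j+n}\), and the function is the same for all
\(1\leq j<N\).

\begin{lemma}\label{lem:small}
Let \(L\) be sufficiently large, and put \(\delta:=e^{-40AL}\). Then, for all
\(N\), \(s\), \(n\geq1\) and \(1\leq j\leq N\),
\[
  \EE\bigl[|d_j^n|\bigm|\mathcal G_{j-n-1}\bigr]\leq\delta^n,
  \qquad\EE|d_0^n|\leq\delta^n.
\]
Moreover, \(w_j^n\to w_j\) in \(L^1\) as \(n\to\infty\), for \(0\leq j\leq N\).
\end{lemma}

\begin{proof}
We have \(d_j^1=d_j^2=0\), so let \(n\geq3\). Exclude for now the site \(j=0\)
in case \ref{B2}. Put \(t_0:=(j-n+1)L\). By \eqref{eq:recursion}, the process
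defining \(w_j^n\) is
\[
  \Re Y_{t_0}(t-t_0)+\Re\int_{E_{j,n}}g(t-u)\,\dd W_u,\qquad t\in\Delta_j.
\]
The first term is \(\mathcal G_{j-n-1}\)-measurable, and the noise on
\(E_{j,n}\) is independent of \(\mathcal G_{j-n-1}\). The process defining
\(w_j^{n-1}\) is obtained by subtracting the integral of \(h\) over
\(E_{j,n}\setminus E_{j,n-1}\). This set has distance at least
\((n-2)L\geq nL/3\) from \(\Delta_j\). Lemma~\ref{lem:stable}, applied
conditionally, gives the bound \(CLe^{-anL/24}\). For large \(L\) this is at
most \(e^{-anL/25}=\delta^n\).

For \(j=0\) in case \ref{B2}, apply Lemma~\ref{lem:stable} on each interval
\([-iL,(1-i)L]\), \(i\geq0\), with \(m(t)=-e^{-Ht}\), \(E=E_{0,n}\) and
\(R=(n-2+i)L\). Summing over \(i\) only changes the constant. The last assertion
follows in the same way, with \(m(t)=-\chi e^{-Ht}\), \(E=\R\) and
\(E'=\R\setminus E_{j,n}\).
\end{proof}

\subsection{The cluster expansion}

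Fix \(n_*\geq N\) and expand
\[
  \prod_{j=0}^Nw_j^{n_*}
  =\sum_{0\leq n_0,\ldots,n_N\leq n_*}\ \prod_{j=0}^Nd_j^{n_j}.
\]
Attach to the site \(j\) the real interval \(I_j:=[j-n_j,j+n_j]\). The connected
components of \(\bigcup_jI_j\) divide \(\{0,\ldots,N\}\) into sets of consecutive
sites. For such a set \(\Lambda\), let
\[
  \Phi_\Lambda:=\sum\prod_{j\in\Lambda}d_j^{n_j},
\]
where the sum is over all \((n_j)_{j\in\Lambda}\) with \(0\leq n_j\leq n_*\) for
which \(U:=\bigcup_{j\in\Lambda}I_j\) is connected and
\(U\cap\{0,\ldots,N\}=\Lambda\). Then
\begin{equation}\label{eq:clusters}
  \prod_{j=0}^Nw_j^{n_*}=\sum\Phi_{\Lambda_1}\cdots\Phi_{\Lambda_p},
\end{equation}
summed over all partitions of \(\{0,\ldots,N\}\) into sets of consecutive sites.
If \(0\notin\Lambda\), the left endpoint of \(U\) is \(\min\Lambda\). If
\(N\notin\Lambda\), its right endpoint is \(\max\Lambda\). In particular,
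\(\Phi_\Lambda\) does not depend on \(n_*\) unless \(\Lambda=\{0,\ldots,N\}\).

Put \(\kappa:=8\delta^{1/16}\). We take \(L\) so large that
\(\kappa\leq e^{-2AL}\leq1/2\).

\begin{lemma}\label{lem:cluster}
If \(0\in\Lambda\), then \(\|\Phi_\Lambda\|_4\leq8\kappa^{|\Lambda|-1}\). If
\(i:=\min\Lambda\geq1\), then
\[
  \EE\bigl[\Phi_\Lambda^4\bigm|\mathcal G_{i-1}\bigr]^{1/4}
  \leq8\kappa^{|\Lambda|-1}.
\]
\end{lemma}

\begin{proof}
Group the terms of \(\Phi_\Lambda\) according to the family \(\mathcal A\) of
those intervals \(I_j\) that are maximal under inclusion. This family has union
\(U\). Fix \(\mathcal A\), and let \(j\in\Lambda\) be a site that is not the
centre of one of its members. The only condition on \(n_j\) is that \(I_j\) lie
in a member of \(\mathcal A\). It has the form \(0\leq n_j\leq N_j\), where
\(N_j\) depends only on \(\mathcal A\). The sum over \(n_j\) telescopes to
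\(w_j^{N_j}\in\{0,1\}\). Hence
\begin{equation}\label{eq:antichain}
  |\Phi_\Lambda|\leq\sum_{\mathcal A}\ \prod_{I_j\in\mathcal A}|d_j^{n_j}|.
\end{equation}

Suppose that \(U\) has length \(l\geq1\). Choose a minimal subfamily of
\(\mathcal A\) covering \(U\), and number its members from left to right. By
minimality, those with odd numbers are pairwise disjoint, and so are those with
even numbers. One of the two classes has total length at least \(l/2\), so its
radii \(n_j\geq1\) sum to at least \(l/4\). Bound the factors outside this class
by one. Then apply Lemma~\ref{lem:small} to the remaining factors from right to
left. This is possible because the factors to the left of \(I_j\) are
\(\mathcal G_{j-n_j-1}\)-measurable. The site \(0\), if it occurs, is the
leftmost one, so its unconditional bound suffices. If \(i\geq1\), all the
\(\sigma\)-fields used contain \(\mathcal G_{i-1}\). Thus the product in
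\eqref{eq:antichain}, which is an indicator, has expectation at most
\(\delta^{l/4}\), conditionally on \(\mathcal G_{i-1}\) when \(i\geq1\). This
bound is trivial for \(l=0\).

No member of \(\mathcal A\) contains another, so \(\mathcal A\) is determined by
its set of left endpoints and its set of right endpoints. There are therefore at
most \(4^{l+1}\) families with a given union of length \(l\). There are at most
\(l+1\leq2^l\) such unions containing \(\Lambda\), and \(l\geq|\Lambda|-1\).
Minkowski's inequality bounds the fourth norm by
\[
  \sum_{l\geq|\Lambda|-1}2^l\,4^{l+1}\delta^{l/16}
  \leq8\kappa^{|\Lambda|-1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:periodic}
For every sufficiently large \(L\) there are finitely many
\(\vartheta_i\in\mathbb C\), distinct modulo \(2\pi i/L\), and finitely many
bounded measurable \(L\)-periodic functions \(\pi_{i,m}\) such that
\begin{equation}\label{eq:periodic}
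  q(t)=\sum_{i,m}t^me^{-\vartheta_it}\pi_{i,m}(t)+O(e^{-At}).
\end{equation}
\end{proposition}

\begin{proof}
Consider a partition in \eqref{eq:clusters} with at least two parts. Its parts
are of three kinds.

An interior part \(\Lambda=\{j+1,\ldots,j+m\}\) contributes a bounded function of
\(S_{j+1},\ldots,S_{j+m}\), which depends only on \(m\). Define
\[
  R_mF(S_j):=\EE[\Phi_\Lambda F(S_{j+m})\mid\mathcal G_j].
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:cluster},
\(|R_mF|^2\leq64\kappa^{2m-2}\,\mathsf P^m|F|^2\). Hence
\(\|R_m\|\leq8\kappa^{m-1}\) on \(L^2(\nu)\).

The first part \(\Lambda=\{0,\ldots,m-1\}\) contributes a
\(\mathcal G_{m-1}\)-measurable variable. Put
\(u_m(F):=\EE[\Phi_\Lambda F(S_{m-1})]\). H\"older's inequality and the \(L^3\)
bound on the density of \(S_{m-1}\) give
\[
  |u_m(F)|\leq\|\Phi_\Lambda\|_4\,\|F(S_{m-1})\|_{4/3}
  \leq C_L\kappa^m\|F\|_{L^2(\nu)}.
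\]

For the last part \(\Lambda=\{N-m+1,\ldots,N\}\), write
\(\EE[\Phi_\Lambda\mid\mathcal G_{N-m}]=v_{m,s}(S_{N-m})\). The function
\(v_{m,s}\) does not depend on \(N\), is measurable in \(s\), and is bounded by
\(8\kappa^{m-1}\).

Take expectations in \eqref{eq:clusters}, use the Markov property, and let
\(n_*\to\infty\). Only the trivial partition depends on \(n_*\). Its
contribution converges by Lemma~\ref{lem:small}, and the limit \(e_N(s)\)
satisfies \(|e_N(s)|\leq8\kappa^N\). Define
\[
  R(z):=\sum_{m\geq1}z^mR_m,\qquad u(z):=\sum_{m\geq1}z^mu_m,\qquad
  v_s(z):=\sum_{m\geq1}z^mv_{m,s}.
\]
Summing over the number of interior parts gives, for small \(|z|\),
\begin{equation}\label{eq:renewal}
  \sum_{N\geq1}q(NL+s)z^{N+1}
  =\sum_{N\geq1}e_N(s)z^{N+1}+u(z)\bigl((I-R(z))^{-1}v_s(z)\bigr).
\end{equation}
The four power series on the right converge in the disc \(|z|<e^{2AL}\), and are
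bounded on smaller discs uniformly in \(s\).

Each \(R_m\) satisfies \(|R_mF|\leq C_m\mathsf P^m|F|\). A product of four such
operators is therefore dominated by a multiple of \(\mathsf P^n\) with
\(n\geq4\), and so is Hilbert--Schmidt. Hence \(R(z)^4\) is compact. Since
\(R(0)=0\), the analytic Fredholm theorem \cite[Theorem~VI.14]{RS} shows that
\[
  (I-R(z))^{-1}=\bigl(I+R(z)+R(z)^2+R(z)^3\bigr)\bigl(I-R(z)^4\bigr)^{-1}
\]
is meromorphic in the disc. Its poles do not depend on \(s\).

Choose a circle \(|z|=\rho\), with \(e^{AL}<\rho<e^{2AL}\), that contains no
pole, and let \(z_i\neq0\) be the poles inside it. The residue theorem applied
to \eqref{eq:renewal} gives
\[
  q(NL+s)=\sum_{i,m}N^mz_i^{-N}c_{i,m}(s)+O(\rho^{-N}),
\]
uniformly in \(s\), with finitely many bounded measurable functions
\(c_{i,m}\). Write \(z_i=e^{\vartheta_iL}\) and \(N=(t-s)/L\) to obtain
\eqref{eq:periodic}.
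\end{proof}

\subsection{Removal of the periodicity}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By \eqref{eq:periodic}, the Laplace transform
\(\int_0^\infty e^{-\zeta t}q(t)\,\dd t\) extends meromorphically to
\(\{\Re\zeta>-A\}\). Its poles there lie in the finitely many disjoint
progressions
\[
  \zeta_{j,n}:=-\vartheta_j+2\pi in/L,\qquad n\in\mathbb Z.
\]
The principal part at \(\zeta_{j,n}\) is
\(\sum_mm!\,\widehat\pi_{j,m}(n)(\zeta-\zeta_{j,n})^{-m-1}\), where
\(\widehat\pi_{j,m}(n)\) is the \(n\)-th Fourier coefficient of \(\pi_{j,m}\).

Proposition~\ref{prop:periodic} also applies with block length \(\sqrt2L\). So
the same poles lie in finitely many progressions with step
\(2\pi i/(\sqrt2L)\). Two progressions with incommensurable steps have at most
one point in common. The transform therefore has only finitely many poles in
\(\{\Re\zeta>-A\}\).

Consequently, if \(\Re\vartheta_j<A\), then \(\pi_{j,m}\) has finitely many
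nonzero Fourier coefficients and agrees almost everywhere with a trigonometric
polynomial. The other terms of \eqref{eq:periodic} are \(O(e^{-At/2})\). We
obtain an exponential polynomial \(\pi\), which we may take to be real, such that
\[
  |q(t)-\pi(t)|\leq Ce^{-At/2}
\]
for almost every large \(t\). Since \(q\) is monotone and \(\pi\) is continuous,
the bound holds for every large \(t\). As \(A\) was arbitrary, \(q\) has a
complete expansion.
\end{proof}

\end{document}
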